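\documentclass[12pt]{article}
\usepackage[margin=0.8in]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\Per}{\operatorname{Per}_\sigma}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}

\begin{document}

\title{One-dimensional symmetry for a nonlocal variational model\\ with degenerate and arbitrary potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study De Giorgi's problem for the energy
\[
\frac12\iint_{\R^{2n}\setminus(\R^n\setminus\Omega)^2}\frac{|u(x)-u(y)|^p}{|x-y|^{n+sp}}\,dx\,dy+\int_\Omega W(u(x))\,dx,
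\]
where $p\in(1,+\infty)$ and $s\in(0,\frac1p)$. We prove that bounded monotone solutions in $\R^3$ are one-dimensional for every $W\in C^1$, also when the kernel is anisotropic.

If $sp$ is close to $1$, we show that entire minimizers are one-dimensional up to dimension $7$ for every continuous double-well potential. If also $p\ge2$ and $W(u)=(1-u^2)^m$ with $m\ge2$, monotone solutions are one-dimensional up to dimension $8$, with no assumption on their limits.

These results follow from a regularity theorem for level sets whose constants do not depend on $W$. They are new already for $p=2$.
\end{abstract}

\section{Introduction}

In a phase coexistence model, the state of a material is a function $u$ with values in $[-1,1]$, and its energy has two parts. A potential term favors the pure phases $\pm1$, and an interaction term charges the variations of $u$. For long-range interactions, the second term is usually the $p$-th power of the Gagliardo seminorm of $W^{s,p}$. We consider the genuinely nonlocal range $sp<1$, in which interfaces are governed at large scales by the fractional perimeter, see~\cite{CRS,SV12}.

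In this range Dipierro, Farina, Giacomin and Valdinoci~\cite{DFGV} obtained density estimates for minimizers with degenerate potentials, such as
\begin{equation}\label{model}
W(t)=(1-t^2)^m,\qquad m\ge p,
\end{equation}
and deduced the Hausdorff convergence of the interfaces; see also~\cite{DFGV2,SZ}. In the classical theory, such estimates are the first step towards the classification of entire solutions. That classification is the subject of this paper.

\subsection{One-dimensional symmetry}

De Giorgi asked whether bounded solutions of $-\Delta u=u-u^3$ in $\R^n$ that are monotone in one direction depend on one variable only, when $n\le8$. This was proved for $n=2$ in~\cite{GG} and for $n=3$ in~\cite{AC}, and in these dimensions it holds for every nonlinearity~\cite{AAC}. Savin~\cite{Sav09} treated minimizers for $n\le7$ and monotone solutions with limits $\pm1$ for $n\le8$. There are counterexamples for $n\ge9$, see~\cite{dPKW}. The removal of the assumption on the limits is addressed in the recent preprints~\cite{CFFFS,LLW,OAI}.

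For the fractional Laplacian, the planar case is in~\cite{CS,SiV}. In $\R^3$, Cabr\'e and Cinti~\cite{CC} treated general nonlinearities when $s\ge\frac12$; for higher dimensions in that range see~\cite{Sav18,FS}. When $s<\frac12$, the energy in $B_R$ grows like $R^{n-2s}$, which is too fast for the method of~\cite{AC,CC}. The basic tool has instead been the improvement of flatness of Dipierro, Serra and Valdinoci~\cite{DSV}. For nondegenerate double-well potentials, it reduces the study of minimizers to that of nonlocal minimal cones, and it yields the three-dimensional theorem of~\cite{DFV}. Cabr\'e, Cinti and Serra~\cite{CCS} extended the reduction to stable solutions of $(-\Delta)^su=u-u^3$. Combined with~\cite{DSTV}, this settles De Giorgi's problem for that equation when $n\le8$ and $s$ is slightly below $\frac12$.

For non-homogeneous kernels and for $p\ne2$, the results known to us in the range $sp<1$ concern the plane, see for instance~\cite{HRSV,Buc}.

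\subsection{Degenerate potentials and nonlinear interactions}

The method of~\cite{DSV} uses barriers built from the one-dimensional layer. It relies on the linearity of the operator and on the decay that comes from $W''(\pm1)>0$. For~\eqref{model} the layer decays like a power that tends to zero as $m$ grows~\cite{DDPV}, and for a general potential no rate is available.

We use stability instead. When $p=2$, the derivative $\phi=\partial_eu$ of a stable solution satisfies
\begin{equation}\label{idea}
\int\phi_-(x)\left(\int\frac{(\eta(x)-\eta(y))_+^2}{|x-y|^{n+2s}}\,\phi(y)\,dy\right)dx\le0
\end{equation}
for every cutoff $\eta\ge0$. The potential does not appear, and the inner integral is linear in $\phi$. Moreover, since $2s<1$, its kernel has an integrable gradient. After an integration by parts, the inner integral therefore depends continuously on $u$ in $L^1_{\rm loc}$. If $u$ is close to a function that increases in the direction $e$, this integral is positive except near the edge of the support of $\eta$, and an iteration of~\eqref{idea} gives $\phi_-=0$ in a smaller ball.

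The use of the interaction between $\phi_+$ and $\phi_-$ goes back to~\cite{SV13,CSV}, and it is the source of the $BV$ estimates in~\cite{CSV,FS,CCS}. The new ingredients here are the one-sided inequality~\eqref{idea} and its iteration. The conclusion is related to the gradient estimate for nonlocal minimal graphs in~\cite{CaCo}. Unlike~\cite{DSV}, our method says nothing about unstable solutions.

\subsection{Mathematical framework and main results}

Let $n\ge2$, $p\in(1,+\infty)$, $s\in(0,\frac1p)$ and $\sigma:=sp$. We consider even kernels $K\in C^2(\R^n\setminus\{0\})$ such that, for a fixed $\Lambda\ge1$,
\begin{equation}\label{ker}
K(z)\ge\Lambda^{-1}|z|^{-n-\sigma}\qquad\text{and}\qquad|D^jK(z)|\le\Lambda|z|^{-n-\sigma-j}\quad\text{for }j=0,1,2.
\end{equation}
We call $|z|^{-n-\sigma}$ the standard kernel. In double integrals we write $\delta u:=u(x)-u(y)$ and $K:=K(x-y)$, and we omit $dx\,dy$. With $Q_\Omega:=\R^{2n}\setminus(\R^n\setminus\Omega)^2$ and $W\in C([-1,1])$, set
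\[
\cK(u,\Omega):=\frac12\iint_{Q_\Omega}|\delta u|^pK\qquad\text{and}\qquad\cE(u,\Omega):=\cK(u,\Omega)+\int_\Omega W(u).
\]

\begin{defn}
Let $u:\R^n\to[-1,1]$. We call $u$ a minimizer in a bounded open set $\Omega$ if $\cE(u,\Omega)$ is finite and does not exceed $\cE(w,\Omega)$ for any $w:\R^n\to[-1,1]$ equal to $u$ outside $\Omega$. An entire minimizer is a minimizer in every ball.

If $W\in C^1$, we call $u$ a solution if $u\in W^{s,p}_{\rm loc}(\R^n)$ and
\begin{equation}\label{EL}
\frac p2\iint|\delta u|^{p-2}\delta u\,\delta\xi\,K+\int W'(u)\,\xi=0
\end{equation}
for all bounded $\xi\in W^{s,p}(\R^n)$ with compact support. A solution is monotone if it is strictly increasing in $x_n$. If $p\ge2$ and $W\in C^2$, a solution is stable if, for the same $\xi$,
\begin{equation}\label{stab}
\frac{p(p-1)}2\iint|\delta u|^{p-2}(\delta\xi)^2K+\int W''(u)\,\xi^2\ge0.
\end{equation}
\end{defn}

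We say that $u$ is \emph{one-dimensional} if $u(x)=U(\omega\cdot x)$ for a unit vector $\omega$ and a nondecreasing, possibly constant, function $U$. A \emph{blow-down} of $u$ is a limit in $L^1_{\rm loc}$ of $u(R_k\,\cdot)$ with $R_k\to+\infty$.

Our first result is the counterpart of~\cite{AAC,CC} for $sp<1$.

\begin{thm}[Arbitrary nonlinearities in $\R^3$]\label{T3}
Let $K$ satisfy~\eqref{ker} and let $W\in C^1([-1,1])$. Then every monotone solution in $\R^3$ is one-dimensional.
\end{thm}

After an affine change of $u$, this covers all bounded monotone solutions of $(-\Delta)^s_pu=f(u)$ in $\R^3$ with $f$ continuous. The theorem rests on a criterion valid in every dimension.

\begin{thm}[Rigidity from one blow-down]\label{TR}
Let $K$ satisfy~\eqref{ker}. Let $u$ be an entire minimizer, a monotone solution, or a stable solution with $p=2$. If some blow-down $v$ of $u$ satisfies $\partial_ev\ge0$ and $\partial_ev\not\equiv0$ for some $e\in\R^n$, then $u$ is one-dimensional.
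\end{thm}

For the standard kernel, the fractional perimeter is $\Per(E,\Omega):=\cK(\chi_E,\Omega)$. A set $E$ is \emph{nontrivial} if $E$ and its complement have positive measure. It is \emph{stationary} if the first derivative of $\Per$ vanishes along the flow of every smooth compactly supported vector field, and \emph{stable} if, in addition, the second derivative is nonnegative. For $d\ge2$ consider the following properties.
\begin{itemize}
\item[$(\mathrm M_d)$] Every nontrivial entire minimizer of $\Per$ in $\R^d$ is a half-space.
\item[$(\mathrm S_d)$] For $3\le j\le d$, every nontrivial stable cone in $\R^j$ whose boundary is smooth away from the origin is a half-space.
\end{itemize}

\begin{thm}[Minimizers]\label{TM}
Let $K$ be the standard kernel and assume $(\mathrm M_d)$. Let $W$ be continuous, with $W(\pm1)=0$ and $W>0$ in $(-1,1)$. Then every entire minimizer in $\R^d$ is one-dimensional. If $W\in C^1$, so is every monotone solution in $\R^{d+1}$ that tends pointwise to $\pm1$ as $x_{d+1}\to\pm\infty$.
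\end{thm}

To remove the assumption on the limits, we suppose that $W\in C^2([-1,1])$, $W(\pm1)=0$ and, for some $t_0\in(-1,1)$ and $C>0$,
\begin{equation}\label{bist}
\begin{gathered}
W'>0\ \text{ in }(-1,t_0),\qquad W'<0\ \text{ in }(t_0,1),\qquad W''(t_0)<0,\\
W(t)\le C(1-t^2)|W'(t)|\quad\text{for $t$ near }\pm1.
\end{gathered}
\end{equation}
The last condition holds whenever $W$ is convex near $\pm1$. Thus the wells may be flat to any order, including infinite order, and $(1-t^2)^m$ is allowed for every $m\ge2$.

\begin{thm}[De Giorgi's problem without limits]\label{TD}
Let $K$ be the standard kernel and $p\ge2$. Assume $(\mathrm S_d)$ and~\eqref{bist}. Then every monotone solution in $\R^{d+1}$ is one-dimensional. If $p=2$, so is every stable solution in $\R^d$.
\end{thm}

Property $(\mathrm M_d)$ follows from the flatness of minimizing cones in $\R^d$, see~\cite{CRS,FiV}. Hence it holds for $d=2$ by~\cite{SV13}, and for $d\le7$ and $\sigma$ close to $1$ by~\cite{CV}. Property $(\mathrm S_7)$ holds for $\sigma$ close to $1$ by~\cite[Theorem~1.1]{DSTV}. Both $(\mathrm M_3)$ and $(\mathrm S_3)$ hold for $\sigma$ close to $0$ by~\cite[Theorem~1.1]{Tsi}. We obtain:

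\begin{cor}
There are absolute constants $\sigma_0,\sigma_1\in(0,1)$ such that the hypotheses $(\mathrm M_d)$ and $(\mathrm S_d)$ can be dropped from Theorems~\ref{TM} and~\ref{TD} when $d=2$, when $d=3$ and $sp<\sigma_0$, and when $d\le7$ and $sp>\sigma_1$.
\end{cor}

Property $(\mathrm M_8)$ fails for every $\sigma$, see~\cite{dPW}. We do not address the remaining cases of $(\mathrm M_d)$ and $(\mathrm S_d)$, nor Theorem~\ref{TD} for $p<2$.

The method also gives a local statement.

\begin{thm}[Flat minimizers have Lipschitz level sets]\label{TL}
For every $\nu\in(0,1)$ there exist $\epsilon,\rho\in(0,1)$, depending only on $n$, $s$, $p$, $\Lambda$ and $\nu$, with the following property. Let $W$ be any continuous function and let $u$ be a minimizer in $B_1$ with
\[
\int_{B_1}|u(x)-\operatorname{sign}x_n|\,dx\le\epsilon.
\]
Then $\partial_eu\ge0$ in $B_\rho$ for every unit vector $e$ whose last component is at least $\nu$.
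\end{thm}

Since the constants do not depend on $W$, the Hausdorff convergence in~\cite{DFGV} can be improved at regular points of the limit.

\begin{cor}[Convergence of the interfaces as graphs]\label{CG}
Let $u_\varepsilon$ be minimizers in $\Omega$ with potentials $\varepsilon^{-\sigma}W$, converging in $L^1_{\rm loc}(\Omega)$ to $\chi_E-\chi_{E^c}$. Suppose that $E$ is a $C^1$ domain near $x_0\in\Omega\cap\partial E$. Then for every $\nu>0$ there exists $r>0$ such that, for small $\varepsilon$, each set $\{u_\varepsilon>t\}$ agrees in $B_r(x_0)$ with the epigraph of a $\nu$-Lipschitz function over the tangent plane at $x_0$.
\end{cor}

Section~\ref{Saux} collects auxiliary facts. Section~\ref{Score} contains the main estimate, Theorem~\ref{core}, for a regularized energy. The results above are deduced from it in Sections~\ref{SR}, \ref{S3} and~\ref{SD}. The arguments that justify the regularization are in Appendix~\ref{App}.

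\section{Some auxiliary results}\label{Saux}

\subsection{Results from the literature}

The fractional Sobolev inequality~\cite{DPV} states that, for $r\in(1,+\infty)$ and compactly supported $\psi$,
\begin{equation}\label{sob}
\Big(\int|\psi|^{\frac{rn}{n-\sigma}}\Big)^{1-\frac\sigma n}\le C\iint|\delta\psi|^rK.
\end{equation}

\begin{thm}[\cite{DKP,Coz}]\label{hol}
There exist $\alpha,C>0$, depending only on $n,s,p,\Lambda$, such that every solution satisfies, for all $x\in\R^n$ and $R>0$,
\[
[u]_{C^\alpha(B_R(x))}\le CR^{-\alpha}\big(1+R^\sigma\|W'\|_\infty\big)^{\frac1{p-1}}.
\]
In particular, solutions are uniformly continuous, and they are constant if $W\equiv0$.
\end{thm}

Below, $\partial E$ consists of the points around which every ball meets both $E$ and $E^c$ in positive measure.

\begin{thm}[\cite{MSW,WW}]\label{stat}
Let $E\subset\R^j$ be nontrivial and stationary, with $\Per(E,B_R)\le CR^{j-\sigma}$ for all $R\ge1$.
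\begin{itemize}
\item[(i)] The blow-downs of $E$, and its blow-ups at points of $\partial E$, are nontrivial cones.
\item[(ii)] If a blow-up at $x_0\in\partial E$ is a half-space, then $\partial E$ is smooth near $x_0$.
\end{itemize}
\end{thm}

Part~(i) follows from the monotonicity formula and the strong compactness in~\cite[Lemma~6.2 and Theorem~6.7]{MSW}. Part~(ii) is~\cite[Theorem~1.3]{WW}. We use Theorem~\ref{stat} only to prove Theorem~\ref{TD}.

\subsection{Regularized energies}

For $\tau\in[0,1]$ let
\[
\Phi_\tau(t):=(\tau^2+t^2)^{p/2}-\tau^p,\qquad g_\tau:=\Phi_\tau',\qquad\cK_\tau(u,\Omega):=\frac12\iint_{Q_\Omega}\Phi_\tau(\delta u)K.
\]
Set $q:=\max\{2,p\}$ and $\kappa:=\min\{1,p-1\}$. Since $\Phi_\tau''(t)$ is comparable to $(\tau^2+t^2)^{(p-2)/2}$, for $a,b,t\in[-2,2]$ we have
\begin{equation}\label{Phi}
\begin{gathered}
c|t|^{q-2}\le\Phi_\tau''(t)\le C|t|^{\kappa-1},\qquad c|t|^q\le\Phi_\tau(t)\le C|t|,\\
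c\big(|a-b|^p+\Phi_\tau(a-b)\big)\le|g_\tau(a)-g_\tau(b)|\le C|a-b|^\kappa,
\end{gathered}
\end{equation}
with constants depending only on $p$. Also, the convexity of $|t|^p$ gives
\begin{equation}\label{subm}
\cE(\min\{u,w\},\Omega)+\cE(\max\{u,w\},\Omega)\le\cE(u,\Omega)+\cE(w,\Omega).
\end{equation}

If $\Psi_h$ is the flow of a field in $C_c^\infty(\Omega,\R^n)$, we call $u\circ\Psi_h^{-1}$ an \emph{inner variation} of $u$. With $j_h:=\det D\Psi_h$, its energy is
\begin{equation}\label{inner}
\frac12\iint_{Q_\Omega}|\delta u|^p\,K(\Psi_h(x)-\Psi_h(y))\,j_h(x)j_h(y)+\int_\Omega W(u)\,j_h.
\end{equation}
By~\eqref{ker}, the first two derivatives in $h$ of the new kernel are bounded by $CK$. Thus~\eqref{inner} is of class $C^2$ in $h$ whenever $u$ has finite energy.

\begin{lem}\label{conv}
Let $B$ be a ball, let $\tau_k\to0$ in $[0,1]$, and let $w_k$ be uniformly bounded functions converging to $w$ in $L^1_{\rm loc}(\R^n)$. If $\int_B\Phi_{\tau_k}(w_k(x+z)-w_k(x))\,dx\le C|z|$ for all $k$ and $z$, then $\Phi_{\tau_k}(\delta w_k)K\to|\delta w|^pK$ in $L^1(Q_B)$.
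\end{lem}

\begin{proof}
For fixed $z=y-x$ there is convergence in $L^1(B)$. Since $\sigma<1$, we can use dominated convergence in $z$ with the majorant $C\min\{|z|,1\}|z|^{-n-\sigma}$.
\end{proof}

\begin{lem}\label{trunc}
Let $|u|\le1$, $\cK_\tau(u,B_r)<+\infty$, $\lambda\ge-1$ and $\psi:=(u-\lambda)_+\chi_{B_r}$. Then, with constants independent of $\tau$,
\[
\cK_\tau(u,B_r)-\cK_\tau(u-\psi,B_r)\ge c\Big(\int\psi^{\frac{qn}{n-\sigma}}\Big)^{1-\frac\sigma n}-C\int_{B_r}\frac{\psi(x)}{(r-|x|)^\sigma}\,dx.
\]
\end{lem}

\begin{proof}
Let $w:=u-\psi$. If $x,y\in B_r$, then $\delta w\,\delta\psi\ge0$, so $\Phi_\tau(\delta u)\ge\Phi_\tau(\delta w)+\Phi_\tau(\delta\psi)$. If $x\in B_r$ and $y\notin B_r$, the same holds up to an error $C\psi(x)$, because $\Phi_\tau$ is Lipschitz on $[-2,2]$. Now integrate and use~\eqref{Phi} and~\eqref{sob}.
\end{proof}

\subsection{Minimizers with a constant blow-down}

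For the potentials in~\cite{DFGV}, the next lemma follows from the density estimates proved there. We need it for arbitrary $W$. As in~\cite{DFGV}, the proof combines the Sobolev inequality with an iteration.

\begin{lem}\label{liou}
Let $W$ be continuous and let $u$ be an entire minimizer. Every blow-down of $u$ takes values in $\{W=\min W\}$. If one of them is constant, then $u$ is constant.
\end{lem}

\begin{proof}
Assume $\min W=0$. Replacing $u$ in $B_R$ by a zero of $W$ gives $\cE(u,B_R)\le CR^{n-\sigma}$, which implies the first claim.

Suppose that $u(R_k\,\cdot)$ converges to a constant $t_*$. We show that
\begin{equation}\label{below}
u\le\bar t\quad\text{whenever $\bar t>t_*$ and $W(\bar t)>0$.}
\end{equation}
Minimality, Lemma~\ref{trunc} with $\lambda=t_*$ and $r=R_k$, and dominated convergence give
\begin{equation}\label{smallW}
R_k^{\sigma-n}\int_{B_{R_k}\cap\{u>t_*\}}W(u)\le C\int_{B_1}\frac{(u(R_kx)-t_*)_+}{(1-|x|)^\sigma}\,dx\longrightarrow0.
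\end{equation}
Fix $\ell>0$ with $W>0$ on $[\bar t-\ell,\bar t]$, and let $M\ge1$. For $R\ge R_0(M)$, let $\lambda_R$ be the largest point of $[t_*,\bar t]$ where $W=MR^{-\sigma}$. If $R_0$ is large, $\lambda_R$ is well defined, nonincreasing in $R$ and smaller than $\bar t-\ell$. Also, $W\ge MR^{-\sigma}$ on $[\lambda_R,\bar t]$. Set
\[
a(R):=R^{-n}|\{\lambda_R<u\le\bar t\}\cap B_R|,\qquad b(R):=R^{-n}|\{u>\bar t\}\cap B_R|,\qquad Y:=a+Mb.
\]
For $R\ge2R_0$ and $r\in(R/2,R)$ we have
\[
R^{\sigma-n}\int_{B_r\cap\{u>\lambda_R\}}\big(W(u)-W(\lambda_R)\big)\ge cMa(R/2)-Mb(R).
\]
We use minimality and Lemma~\ref{trunc} with $\lambda=\lambda_R$, and we average in $r$. This gives
\[
b(R/2)^{1-\frac\sigma n}+Ma(R/2)\le CY(R),\qquad\text{so}\qquad Y(R/2)\le\frac CM\,Y(R)+CM\,Y(R)^{\frac n{n-\sigma}},
\]
with $C$ independent of $M$. Choose $M:=4C$. Then $Y(R/2)\le Y(R)/2$ whenever $Y(R)$ is small. By~\eqref{smallW}, $Y(R_k)\to0$. Hence for every $R\ge R_0$ there are $\rho_k\in[R,2R)$ with $Y(\rho_k)\to0$. Thus $b(R)=0$, which proves~\eqref{below}.

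By~\eqref{below} and the symmetric statement, $u$ takes values in an interval on which $W=0$. Truncating competitors to this interval, we see that $u$ minimizes $\cK$. By Theorem~\ref{hol}, $u$ is constant.
\end{proof}

\section{Propagation of monotonicity}\label{Score}

\begin{defn}\label{regdef}
A function $u:\R^n\to[-1,1]$ is a regular state in a ball $B$, with parameter $\tau\in(0,1]$, if $u\in H^{\sigma/2}_{\rm loc}(B)$ and there exist $K$ as in~\eqref{ker} and $W\in C^2([-1,1])$ such that
\[
\frac12\iint g_\tau(\delta u)\,\delta\xi\,K+\int W'(u)\xi=0\qquad\text{and}\qquad\frac12\iint\Phi_\tau''(\delta u)(\delta\xi)^2K+\int W''(u)\xi^2\ge0
\]
for all $\xi\in H^{\sigma/2}(\R^n)$ with compact support in $B$.
\end{defn}

This notion is invariant under translations, rotations and dilations. The estimates of this section are independent of $\tau$ and $W$, and we write $\Phi$ and $g$ for $\Phi_\tau$ and $g_\tau$.

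Fix a unit vector $e$. For any $u:\R^n\to[-1,1]$, $t\in[-1,1]$ and $\zeta\in W^{1,1}(\R^n)$, define
\begin{equation}\label{It}
I_t[\zeta]:=-\int g(u-t)\,\partial_e\zeta=\int_{-1}^1\Phi''(\lambda-t)P_\zeta(\lambda)\,d\lambda,\qquad P_\zeta(\lambda):=-\int_{\{u>\lambda\}}\partial_e\zeta.
\end{equation}
If $\zeta$ is Lipschitz and $u$ is in $H^1$ near its compact support, then, with $\phi:=\partial_eu$, the chain rule gives
\begin{equation}\label{chain}
I_t[\zeta]=\int\zeta\,\Phi''(u-t)\,\phi\qquad\text{and}\qquad\int_AP_\zeta=\int\zeta\,\chi_A(u)\,\phi
\end{equation}
for every Borel set $A\subset[-1,1]$. The following lemma is proved in Appendix~\ref{App}.

\begin{lem}\label{lin}
Let $u$ be a regular state in $B$. Then $\phi=\partial_eu\in H^{\sigma/2}_{\rm loc}(B)$. Given $\theta\in C_c^\infty(B,[0,1])$, set
\begin{gather*}
J:=\theta(x)\theta(y)\Phi''(\delta u)K,\qquad f(x):=I_{u(x)}\big[(1-\theta)K(x-\cdot)\big],\\
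a(x):=W''(u(x))+\int(1-\theta(y))\Phi''(\delta u)K\,dy,\qquad\cQ(\psi,\xi):=\frac12\iint J\,\delta\psi\,\delta\xi+\int a\psi\xi.
\end{gather*}
Then $\cQ(\phi,\xi)=\int f\xi$ and $\cQ(\xi,\xi)\ge0$ for all $\xi\in H^{\sigma/2}(\R^n)$ supported in the interior of $\{\theta=1\}$.
\end{lem}

We write $\phi=\phi_+-\phi_-$ for the decomposition into positive and negative parts.

\begin{prop}\label{two}
Let $u$ be a regular state in $B$ and let $0\le\eta\in C_c^\infty(B)$. Set
\[
\zeta_x(y):=(\eta(x)-\eta(y))_+^2K(x-y),\qquad T(x):=I_{u(x)}[\zeta_x],\qquad N(x,y):=\big(\phi(x)\phi(y)\big)_-.
\]
Then
\begin{equation}\label{key}
\int T\,\phi_-\le0
\end{equation}
and
\begin{equation}\label{defect}
\iint\eta(x)\eta(y)\,\Phi''(\delta u)\,N\,K\le C\|\nabla\eta\|_\infty^2\,\cK_\tau(u,\operatorname{supp}\eta).
\end{equation}
\end{prop}

Since $\sigma<1$, we have $\zeta_x\in W^{1,1}(\R^n)$, so $T$ is well defined. Also, $T(x)=0$ if $\eta(x)=0$.

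\begin{proof}
Take $\theta=1$ near $\operatorname{supp}\eta$. We use the identity
\begin{equation}\label{alg}
(\delta(\eta w))^2=\delta w\,\delta(\eta^2w)+w(x)w(y)(\delta\eta)^2
\end{equation}
with $w=\phi_-$. By Lemma~\ref{lin},
\[
\cQ(\phi_-,\eta^2\phi_-)=\cQ(\phi_+,\eta^2\phi_-)-\int f\eta^2\phi_-=-\iint J\,\eta(x)^2\phi_-(x)\phi_+(y)-\int f\eta^2\phi_-.
\]
Therefore the inequality $\cQ(\eta\phi_-,\eta\phi_-)\ge0$ reads
\begin{equation}\label{basic}
\iint J\,\eta(x)^2\phi_-(x)\phi_+(y)+\int f\eta^2\phi_-\le\frac12\iint J\,\phi_-(x)\phi_-(y)(\delta\eta)^2.
\end{equation}
On the right, symmetry allows us to replace $\frac12(\delta\eta)^2$ by $(\delta\eta)_+^2$. On the left, $\eta(x)^2\ge(\delta\eta)_+^2$. Hence
\[
\int\phi_-(x)\Big(\int J\,(\delta\eta)_+^2\,\phi(y)\,dy+\eta(x)^2f(x)\Big)dx\le0.
\]
The integrals converge absolutely because $\phi\in L^2_{\rm loc}(B)$. For almost every $x$, the two terms in brackets are $I_{u(x)}[\theta\zeta_x]$ and $I_{u(x)}[(1-\theta)\zeta_x]$. This proves~\eqref{key}.

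Next we add~\eqref{basic} to the same inequality for $-e$. Since
\[
\phi_-(x)\phi_-(y)+\phi_+(x)\phi_+(y)=\phi(x)\phi(y)+N,
\]
we obtain
\[
\iint J\,\eta(x)\eta(y)N\le\frac12\iint J\,\phi(x)\phi(y)(\delta\eta)^2+\int f\eta^2\phi=-\frac12\iint\Phi(\delta u)\,\partial_e^x\partial_e^y\big[(\delta\eta)^2K\big].
\]
The equality is an integration by parts in both variables. To justify it, cut off the diagonal at scale $\rho$. The additional terms are bounded by a multiple of the integral of $\Phi(\delta u)K$ over $Q_{\operatorname{supp}\eta}\cap\{|x-y|<\rho\}$, which tends to zero. Finally, $|\partial_e^x\partial_e^y[(\delta\eta)^2K]|\le C\|\nabla\eta\|_\infty^2K$ by~\eqref{ker}, and~\eqref{defect} follows.
\end{proof}

We first use~\eqref{defect} to extend to all $p$ the energy estimate of~\cite{CSV,CCS}.

\begin{lem}\label{energy}
Let $u$ be a regular state in $B_3$. Then $\cK_\tau(u,B_1)\le C$,
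\begin{equation}\label{transl}
\int_{B_1}\Big(|u(x+z)-u(x)|^p+\Phi\big(u(x+z)-u(x)\big)\Big)dx\le C|z|\qquad\text{for all }z\in\R^n,
\end{equation}
and
\begin{equation}\label{BV}
\Big(\int_{B_{1/2}}|\phi|\Big)\ \inf_{t\in[-1,1]}\int_{B_{1/2}}\Phi''(u-t)|\phi|\le C,
\end{equation}
where $C$ depends only on $n,s,p,\Lambda$.
\end{lem}

\begin{proof}
Let $\frac12\le r<R\le2$ and $\ell:=R-r$. Take $\eta\in C_c^\infty(B_R,[0,1])$ with $\eta=1$ in $B_{r+\ell/2}$ and $|\nabla\eta|\le4/\ell$. Set
\[
m:=\int\eta|\phi|,\qquad F(t):=\int\eta\,\Phi''(u-t)|\phi|,\qquad A:=\ell^{-2}\big(1+\cK_\tau(u,B_R)\big).
\]
Since $|\phi(x)\phi(y)|=\phi(x)\phi(y)+2N$, an integration by parts and~\eqref{defect} give
\begin{equation}\label{mF}
m\inf_{[-1,1]}F\le-\iint\Phi(\delta u)\,\partial_e\eta(x)\,\partial_e\eta(y)+2\iint\eta(x)\eta(y)\Phi''(\delta u)N\le CA.
\end{equation}
Also $\inf F\le\frac12\int_{-1}^1F\le Cm$, so $\inf F\le C\sqrt A$. Now $F(t)=\int\eta|\partial_eg(u-t)|$. Hence the second line of~\eqref{Phi} shows that the integral in~\eqref{transl}, taken over $B_r$, is at most $C|z|\sqrt A$ when $z$ is parallel to $e$ and $|z|\le\ell/2$. The direction $e$ is arbitrary, and the bound is trivial for $|z|>\ell/2$. Integrating in $z$, we find
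\[
\cK_\tau(u,B_r)\le\frac C{R-r}\big(1+\cK_\tau(u,B_R)\big)^{1/2}.
\]
The bounded sequence $b_j:=1+\cK_\tau(u,B_{2-2^{-j}})$ therefore satisfies $b_j\le C2^jb_{j+1}^{1/2}$, which implies $b_0\le C$ and $b_1\le C$. The choice $r=1$, $R=\frac32$ gives~\eqref{transl}, and~\eqref{mF} with $r=\frac12$, $R=1$ gives~\eqref{BV}.
\end{proof}

\begin{thm}\label{core}
Let $v:\R^n\to[-1,1]$ satisfy $\partial_{e_0}v\ge0$ and $\partial_{e_0}v\not\equiv0$, with $|e_0|=1$, and let $R>0$. There exists $\epsilon>0$, depending only on $n,s,p,\Lambda,v,e_0,R$, with the following property. If $u$ is a regular state in $B_{1/\epsilon}$, $e$ is a unit vector, and
\[
\|u-v\|_{L^1(B_{1/\epsilon})}<\epsilon,\qquad|e-e_0|<\epsilon,
\]
then $\partial_eu\ge0$ in $B_R$.
\end{thm}

\begin{proof}
The nonzero measure $\partial_{e_0}v$ gives mass at most $Cr^{n-1}$ to any ball of radius $r$. We cover $B_R$ with finitely many small balls and rescale each of them. In this way we may assume that $R=1$ and that this measure is not concentrated in $\overline{B_4}$. Fix $\zeta^*\in C_c^\infty(\R^n\setminus\overline{B_4},[0,1])$ with positive integral against it.

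Below, constants may depend on $v$, $e_0$ and $\zeta^*$. We write $o(1)$ for quantities that tend to zero with $\epsilon$, uniformly in all other variables.

Let $I^v_t$ be the functional~\eqref{It} for $v$ and $e_0$. The functions $\chi_{\{v>\lambda\}}$ are nondecreasing in the direction $e_0$, so for $v$ we have $P_\zeta\ge0$ whenever $\zeta\ge0$. Moreover, $P_{\zeta^*}$ has positive integral. By~\eqref{Phi}, for all $t\in[-1,1]$,
\begin{equation}\label{pos}
I_t^v[\zeta]\ge0\quad\text{if }\zeta\ge0,\qquad\text{and}\qquad I^v_t[\zeta^*]\ge c>0.
\end{equation}
If $|\nabla\zeta(y)|\le C\min\{|x-y|,1\}|x-y|^{-n-\sigma}$ for some $x\in B_3$, then
\begin{equation}\label{cont}
|I_t[\zeta]-I_t^v[\zeta]|\le C\int\big(|u-v|^\kappa+|e-e_0|\big)|\nabla\zeta|=o(1).
\end{equation}
Set $r_j:=1+2^{-j}$ and $m_j:=\int_{B_{r_j}}\phi_-$. We must show that $m_j\to0$, and we may assume that all $m_j$ are positive.

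\medskip\noindent\emph{Step 1: $m_0=o(1)$.}
By~\eqref{pos} and~\eqref{cont}, $I_t[\zeta^*]\ge c/2$ for all $t$. Hence~\eqref{chain} and~\eqref{BV}, rescaled to a ball containing $\operatorname{supp}\zeta^*$, give $\int_{B_3}|\phi|\le C$.

Take $\eta\in C_c^\infty(B_3,[0,1])$ with $\eta=1$ in $B_2$. For $x\in B_3$ we have $\zeta_x\ge c\,\eta(x)^2\zeta^*$. Thus $T(x)\ge c\,\eta(x)^2-o(1)$ by~\eqref{pos} and~\eqref{cont}. Now~\eqref{key} gives $m_0\le o(1)\int_{B_3}|\phi|=o(1)$.

\medskip\noindent\emph{Step 2: a lower bound for $I_t$.}
Let $\zeta\ge0$ be supported in $B_{r_i}$ and have Lipschitz constant $L$. Then $|P_\zeta|\le CL$, and $\int(P_\zeta)_-\le CLm_i$ by~\eqref{chain}. We split the integral in~\eqref{It} at $|\lambda-t|=m_i$ and use~\eqref{Phi}, obtaining
\begin{equation}\label{lower}
I_t[\zeta]\ge-C\int_{-1}^1|\lambda-t|^{\kappa-1}(P_\zeta)_-\,d\lambda\ge-CL\,m_i^\kappa.
\end{equation}

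\medskip\noindent\emph{Step 3: iteration.}
Take $\theta_i\in C_c^\infty(B_{r_i},[0,1])$ equal to $1$ in $B_{(r_i+r_{i+1})/2}$, with $|\nabla\theta_i|\le C2^i$. Fix $j\ge0$, and let $\eta:=\theta_{j+1}$, $x\in B_{r_{j+1}}$ and $t:=u(x)$. We estimate $T(x)$ by means of the partition into nonnegative functions
\[
1=(1-\theta_0)+\sum_{i=0}^{j-1}(\theta_i-\theta_{i+1})+\theta_j.
\]
On the support of each piece except the last, $\zeta_x=\eta(x)^2K(x-\cdot)$. By~\eqref{pos} and~\eqref{cont},
\[
I_t[(1-\theta_0)\zeta_x]\ge2c_1\,\eta(x)^2,
\]
with $c_1>0$ independent of $j$. For $i<j$, the support of $\theta_i-\theta_{i+1}$ has distance at least $2^{-i-3}$ from $x$. So~\eqref{lower} gives
\[
I_t[(\theta_i-\theta_{i+1})\zeta_x]\ge-C2^{(n+2)i}m_i^\kappa\,\eta(x)^2.
\]
For the last piece we have
\[
|\nabla(\theta_j\zeta_x)(y)|+\frac{(\theta_j\zeta_x)(y)}{|x-y|}\le C8^j|x-y|^{1-n-\sigma}.
\]
Split $\theta_j\zeta_x$ with a cutoff at distance $\rho$ from $x$. The gradient of the inner part has $L^1$ norm at most $C8^j\rho^{1-\sigma}$. The outer part has Lipschitz constant at most $C8^j\rho^{1-n-\sigma}$, and~\eqref{lower} applies to it. Choosing $\rho^n=m_j^\kappa$, we get
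\[
I_t[\theta_j\zeta_x]\ge-C8^jm_j^\gamma,\qquad\gamma:=\frac{\kappa(1-\sigma)}n.
\]
Inserting these three bounds in~\eqref{key}, we conclude that
\begin{equation}\label{rec}
m_{j+2}\le C8^jm_j^{1+\gamma}\qquad\text{provided that}\qquad C\sum_{i<j}2^{(n+2)i}m_i^\kappa\le c_1.
\end{equation}
Choose $A>1$ with $A^\gamma\ge8$ and $A^\kappa\ge2^{n+3}$. Then choose $\mu\in(0,1)$ with $2C\mu^\kappa\le c_1$ and $C\mu^\gamma\le A^{-2}$. By Step~1, if $\epsilon$ is small, $m_j\le\mu A^{-j}$ for $j=0,1$. By~\eqref{rec} and induction, this holds for every $j$. Hence $\phi_-=0$ in $B_1$.
\end{proof}

\section{Proofs of Theorems~\ref{TR} and~\ref{TL} and Corollary~\ref{CG}}\label{SR}

Let $\cS$ be the set of limits in $L^1_{\rm loc}(\R^n)$ of sequences $u_k$, where $u_k$ is a regular state in $B_k$ with parameter $\tau_k\to0$. The kernels and the potentials may depend on $k$. The set $\cS$ is closed and invariant under translations, rotations and dilations. By~\eqref{transl}, every $u\in\cS$ satisfies
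\begin{equation}\label{Sest}
\int_{B_R}|u(x+z)-u(x)|^p\,dx\le CR^{n-1}|z|,\qquad\text{and hence}\qquad\cK(u,B_R)\le CR^{n-\sigma}.
\end{equation}
Thus $\cS$ is compact in $L^1_{\rm loc}$, and Lemma~\ref{conv} applies with $\tau_k=0$ to convergent sequences in $\cS$. Theorem~\ref{core} extends to all $u\in\cS$ by approximation. The next result is proved in Appendix~\ref{App}.

\begin{prop}\label{approx}
\begin{itemize}
\item[(i)] Let $R<R'$, and let $u$ be a minimizer in $B_{R'}$ that is not almost everywhere constant in $B_{R'}\setminus\overline{B_R}$. Then $u$ is a limit in $L^1_{\rm loc}$ of regular states in $B_R$ with parameters tending to zero.
\item[(ii)] Entire minimizers, monotone solutions and, if $p=2$, stable solutions belong to $\cS$.
\end{itemize}
\end{prop}

For a bounded function $w$, consider the closed convex cone $\cD(w):=\{e\in\R^n:\partial_ew\ge0\}$. The function $w$ is one-dimensional if and only if $\cD(w)$ contains a half-space. In view of Proposition~\ref{approx}, Theorem~\ref{TR} is a special case of the following statement.

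\begin{prop}\label{rigid}
Let $u\in\cS$ have a blow-down $v$ with $\partial_{e_0}v\ge0$ and $\partial_{e_0}v\not\equiv0$. Then $u$ is one-dimensional.
\end{prop}

\begin{proof}
Let $L:=\{e:\partial_ev\equiv0\}$, a linear subspace that does not contain $e_0$. Given $e\in\cD(v)\setminus L$, we apply Theorem~\ref{core} to $u(R_k\,\cdot)$. For large $k$ we obtain $\partial_{e'}u\ge0$ in $B_{R_k}$, for all $e'$ in a neighborhood of $e$ independent of $k$. Therefore
\[
\cD(v)\setminus L\subset\operatorname{int}\cD(u).
\]
Since $\cD(u)\subset\cD(v)$, the boundary of $\cD(u)$ lies in $L$. Take a hyperplane that contains $L$ but not $e_0$. The open half-space on the side of $e_0$ meets $\cD(u)$ and avoids its boundary, so it is contained in $\cD(u)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{TL}]
Apply Theorem~\ref{core} with $v=\operatorname{sign}x_n$ and $R=1$. The set of directions in question is compact, so one value $\epsilon_0<1$ works for all of them. Let $\rho:=\epsilon_0/2$. The function $u(\rho\,\cdot)$ is a minimizer in $B_{2/\epsilon_0}$ for a rescaled kernel and potential. If $\epsilon$ is small, its distance from $v$ in $L^1(B_{1/\epsilon_0})$ is less than $\epsilon_0$, and it is not constant in $B_{2/\epsilon_0}\setminus\overline{B_{1/\epsilon_0}}$. The regular states given by Proposition~\ref{approx}(i) are then eventually nondecreasing in $B_1$ in the required directions, and so is their limit.
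\end{proof}

\begin{proof}[Proof of Corollary~\ref{CG}]
Choose coordinates in which the inner normal of $E$ at $x_0$ is vertical. If $r'$ is small and then $\varepsilon$ is small, Theorem~\ref{TL} applies to $u_\varepsilon(x_0+r'\,\cdot)$ with $\nu/\sqrt{1+\nu^2}$ in place of $\nu$. Thus $u_\varepsilon$ is nondecreasing in $B_{\rho r'}(x_0)$ in every direction $(z',z_n)$ with $z_n\ge\nu|z'|$, which is the claim.
\end{proof}

\section{Proofs of Theorems~\ref{T3} and~\ref{TM}}\label{S3}

Inequality~\eqref{defect} limits how often a pattern that is not one-dimensional can occur in an element of $\cS$.

\begin{lem}\label{count}
Suppose that $w:\R^n\to[-1,1]$ is not one-dimensional. Then there exist $L,\epsilon,C>0$ such that, for all $u\in\cS$ and $R\ge L$,
\[
\big|\{z\in B_R:\ \|u(z+\cdot)-w\|_{L^1(B_L)}<\epsilon\}\big|\le CR^{-2}\,\cK(u,B_{3R}).
\]
\end{lem}

\begin{proof}
A closed convex cone $\cD$ with $\cD\cup(-\cD)=\R^n$ contains a half-space. So there is a unit vector $e$ with $\pm e\notin\cD(w)$. Computing $P_\zeta$ for $w$, we find $L$ and nonnegative $\zeta^\pm\in C_c^\infty(B_L)$ with $\pm\int_{-1}^1P_{\zeta^\pm}>0$. By the Lebesgue differentiation theorem, there are disjoint closed intervals $A^\pm$ with $\pm\int_{A^\pm}P_{\zeta^\pm}>0$.

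These two integrals depend continuously on $w\in L^1(B_L)$. Let $\tilde u$ be a regular state in $B_{9R}$, and let $z\in B_R$ satisfy $\|\tilde u(z+\cdot)-w\|_{L^1(B_L)}<2\epsilon$. If $\epsilon$ is small, \eqref{chain} gives
\[
\int_{B_L(z)}\chi_{A^\pm}(\tilde u)\,(\partial_e\tilde u)_\pm\ge c,\qquad\text{and hence}\qquad\iint_{B_L(z)\times B_L(z)}\Phi''(\delta\tilde u)\,N\,K\ge c.
\]
Here we used~\eqref{Phi} and the positive distance between $A^+$ and $A^-$. We integrate over all such $z$ and apply~\eqref{defect} with a cutoff between $B_{2R}$ and $B_{3R}$. The set of such $z$ thus has measure at most $CR^{-2}\cK_\tau(\tilde u,B_{3R})$. Now let $\tilde u\to u$ and $\tau\to0$, using~\eqref{transl}, Lemma~\ref{conv} and the fact that all kernels in~\eqref{ker} are comparable.
\end{proof}

\begin{cor}\label{plane}
If $u\in\cS$ depends on at most two variables, it is one-dimensional.
\end{cor}

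\begin{proof}
Otherwise apply Lemma~\ref{count} with $w=u$. The set on the left contains the part in $B_R$ of a fixed tubular neighborhood of an $(n-2)$-dimensional subspace. By~\eqref{Sest}, $cR^{n-2}\le CR^{n-2-\sigma}$ for large $R$, which is impossible.
\end{proof}

Let $u$ be a monotone solution. We write $u^t(x):=u(x',x_n+t)$, and we denote by $\overline u$ and $\underline u$ the limits of $u^t$ as $t\to+\infty$ and $t\to-\infty$. They belong to $\cS$, and they are solutions by Lemma~\ref{conv}. The next two lemmas adapt arguments from~\cite{AAC,FV,DFV}. The first is proved in Appendix~\ref{App}.

\begin{lem}\label{slide}
Let $u$ be a monotone solution, $B$ a ball and $t>0$. Then $u$ is the unique minimizer of $\cE(\cdot,B)$ among the functions $w$ with $w=u$ outside $B$ and $u^{-t}\le w\le u^t$.
\end{lem}

\begin{lem}\label{monmin}
Let $u$ be a monotone solution whose limits $\underline u$ and $\overline u$ are one-dimensional. Then $u$ minimizes $\cE$ in every ball among functions with values in $[\inf u,\sup u]$, and no blow-down of $u$ is constant.
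\end{lem}

\begin{proof}
We first show that any monotone solution is minimal among competitors $w$ in a ball $B$ with $\underline u\le w\le\overline u$. We may assume that $w$ has finite energy. Let $w_t:=\max\{u^{-t},\min\{w,u^t\}\}$. Then $\cE(u,B)\le\cE(w_t,B)$ by Lemma~\ref{slide}, and
\[
|\delta w_t|^p\le|\delta w|^p+|\delta u^t|^p+|\delta u^{-t}|^p.
\]
By Lemma~\ref{conv} and generalized dominated convergence, $\cE(w_t,B)\to\cE(w,B)$, as required.

Next, if $\overline u=U(\omega\cdot x)$ is not constant, then $U$ is strictly increasing. Indeed, in an open slab where $\overline u$ equals a constant $\lambda$, the equation reads
\[
\int g_0\big(\lambda-\overline u(x+z)\big)K(z)\,dz=-W'(\lambda),
\]
while the left-hand side is strictly decreasing in $\omega\cdot x$. After a rotation, the first paragraph therefore applies to $\overline u$.

Let $w$ be a competitor for $u$ with values in $[\inf u,\sup u]$. Since $\sup\overline u=\sup u$, we obtain $\cE(\overline u,B)\le\cE(\max\{w,\overline u\},B)$. This also holds, trivially, if $\overline u$ is constant. By~\eqref{subm}, replacing $w$ with $\min\{w,\overline u\}$ does not increase the energy. The same argument with $\underline u$ reduces us to $\underline u\le w\le\overline u$, and minimality follows.

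An affine function of $u$ is now an entire minimizer for a suitable continuous potential. The last claim follows from Lemma~\ref{liou}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T3}]
By Corollary~\ref{plane}, $\underline u$ and $\overline u$ are one-dimensional. Let $v\in\cS$ be a blow-down of $u$. It satisfies $\partial_3v\ge0$, and it is not constant by Lemma~\ref{monmin}. If $\partial_3v\not\equiv0$, Proposition~\ref{rigid} applies. Otherwise $v$ is one-dimensional by Corollary~\ref{plane}, and Proposition~\ref{rigid} applies in the direction in which $v$ increases.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{TM}]
Let $u$ be a nonconstant entire minimizer in $\R^n$, and let $v=\lim u(R_k\,\cdot)$ be a blow-down. By Lemma~\ref{liou}, $v=\chi_E-\chi_{E^c}$ with $E$ nontrivial. Let $F$ agree with $E$ outside a ball $B$. We replace $u(R_k\,\cdot)$ in $B$ by $\chi_F-\chi_{F^c}$, which has no potential energy. Minimality, Fatou's lemma and dominated convergence on $B\times B^c$ give $\Per(E,B)\le\Per(F,B)$. If $n=d$, then $E$ is a half-space by $(\mathrm M_d)$, and Theorem~\ref{TR} applies.

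Now let $n=d+1$, and let $u$ be a monotone solution with limits $\pm1$. It is an entire minimizer by Lemma~\ref{monmin}. If $\partial_nv\not\equiv0$, Theorem~\ref{TR} applies. Otherwise $E=E_0\times\R$, and $E_0$ is a minimizer in $\R^d$ by~\cite[Theorem~10.1]{CRS}. Then $E$ is a half-space, and Theorem~\ref{TR} applies again.
\end{proof}

\section{Proof of Theorem~\ref{TD}}\label{SD}

In this section we assume the hypotheses of Theorem~\ref{TD}. We call $u$ \emph{admissible} if it is a stable solution, it belongs to $\cS$, and~\eqref{inner} has zero first derivative and nonnegative second derivative at $h=0$ for every inner variation.

Monotone solutions are admissible by Lemma~\ref{slide}, because $u+h\xi$ and $u\circ\Psi_h^{-1}$ lie between two translates of $u$ for small $h$. Their limits $\underline u$ and $\overline u$ are admissible by Lemma~\ref{conv}. If $p=2$, every stable solution is admissible. Indeed, it is a regular state, so $\xi_h:=u\circ\Psi_h^{-1}-u$ is $O(h)$ in $L^2$ by Lemma~\ref{lin}, and $\xi_h\to0$ uniformly. Since $\cK$ is quadratic, \eqref{EL} and~\eqref{stab} give $\cE(u+\xi_h,\Omega)\ge\cE(u,\Omega)-o(h^2)$.

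For admissible $u$, let $\cC(u)\subset\cS$ be the set of limits of $u(x_k+R_k\,\cdot)$, with $x_k\in\R^n$ and $R_k\to+\infty$. This set is closed and invariant under translations and dilations.

\begin{lem}\label{limits}
Every $v\in\cC(u)$ has the form $\chi_E-\chi_{E^c}$, with $E$ stable.
\end{lem}

\begin{proof}
Let $\beta_1(t):=(t_0-t)(1-t^2)$, and take $\beta_2\in C_c^\infty((-1,1))$ supported in $\{W''<0\}$ with $\beta_2(t_0)=1$. By~\eqref{bist},
\[
W\le C\big(W'\beta_1-W''\beta_2^2\big)\qquad\text{in }[-1,1].
\]
The function $u_k:=u(x_k+R_k\,\cdot)$ is admissible for the potential $R_k^\sigma W$. Given a cutoff $\eta$, test~\eqref{EL} with $\eta^2\beta_1(u_k)$ and~\eqref{stab} with $\eta\beta_2(u_k)$. By H\"older's inequality and~\eqref{Sest},
\[
R_k^\sigma\int\eta^2W(u_k)\le C\,[\eta^2\beta_1(u_k)]_{W^{s,p}(\R^n)}+C\,[\eta\beta_2(u_k)]_{W^{s,p}(\R^n)}^2.
\]
By~\eqref{Sest} and Lemma~\ref{conv}, the right-hand side converges to the same expression for $v$. In particular it is bounded, so $|v|=1$ almost everywhere. But then its limit is zero. Thus $R_k^\sigma W(u_k)\to0$ in $L^1_{\rm loc}$. By Lemma~\ref{conv}, the first two derivatives of~\eqref{inner} for $u_k$ converge to $2^p$ times those of the fractional perimeter of $E$.
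\end{proof}

The next step is a dimension reduction, as in~\cite{CRS,CCS}.

\begin{lem}\label{reduce}
If $v\in\cC(u)$ depends on at most $d$ variables, it is one-dimensional.
\end{lem}

\begin{proof}
We argue by induction on the number $j\le d$ of variables. For $j\le2$ we use Corollary~\ref{plane}. Let $j\ge3$ and, after a rotation, $\{v=1\}=E\times\R^{n-j}$ with $E$ nontrivial.

The set $E$ is stable in $\R^j$. To see this when $j<n$, use in Lemma~\ref{limits} the field $\zeta(x''/L)(X(x'),0)$, where $(x',x'')\in\R^j\times\R^{n-j}$ and $\zeta\ge0$ is a cutoff. Recall that $\int|z|^{-n-\sigma}dz''=c|z'|^{-j-\sigma}$. By~\eqref{inner} and dominated convergence, for $i=1,2$ the $i$-th variation divided by $L^{n-j}$ converges, as $L\to+\infty$, to $c\int\zeta^i$ times the $i$-th variation of $E$ along $X$.

By~\eqref{Sest} and Theorem~\ref{stat}(i), $E$ has a blow-down $F$ that is a nontrivial cone. The cylinder over $F$ defines an element of $\cC(u)$, so $F$ is stable. A blow-up of $F$ at $x_0\in\partial F\setminus\{0\}$ is nontrivial and invariant in the direction $x_0$. It defines an element of $\cC(u)$ that depends on $j-1$ variables, and hence it is a half-space. By Theorem~\ref{stat}(ii), $\partial F$ is smooth away from the origin. So $F$ is a half-space by $(\mathrm S_d)$, and $v$ is one-dimensional by Proposition~\ref{rigid}.
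\end{proof}

It remains to treat constant blow-downs. In~\cite{CCS} they are excluded by a density estimate that uses the nondegeneracy of the wells. We use Lemma~\ref{count} instead.

\begin{prop}\label{adm}
An admissible $u$ that depends on at most $d$ variables is one-dimensional.
\end{prop}

\begin{proof}
By Lemmas~\ref{limits} and~\ref{reduce}, each element of $\cC(u)$ is either $\pm1$ or the signed indicator of a half-space. By Proposition~\ref{rigid}, we may assume that all blow-downs of $u$ are constant. We show that $u$ is then constant.

\medskip\noindent\emph{Step 1: uniformity in the center.}
Let $A(x,R)$ be the average of $u$ over $B_R(x)$. For each $x$, $|A(x,R)|\to1$ as $R\to+\infty$. Suppose that $\cC(u)$ contains a nonconstant element. Then there are $x_k$ and $R_k\to+\infty$ with $A(x_k,tR_k)\to0$ locally uniformly in $t>0$. Let $\rho_k>R_k$ be the first radius with $|A(x_k,\rho_k)|=\frac12$, so that $\rho_k/R_k\to+\infty$. The averages over $B_r$ of a limit of $u(x_k+\rho_k\,\cdot)$ have modulus at most $\frac12$ for all $r\le1$, with equality at $r=1$. No element of $\cC(u)$ has this property.

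Thus $\cC(u)\subset\{\pm1\}$. Since $A$ is continuous, and the two wells play symmetric roles, we may assume that
\begin{equation}\label{sparse}
\lim_{R\to+\infty}\ \sup_{x\in\R^n}A(x,R)=-1.
\end{equation}

\medskip\noindent\emph{Step 2: the energy controls the volume.}
Set
\[
V(R):=\sup_x|\{u>t_0\}\cap B_R(x)|\qquad\text{and}\qquad G(R):=\sup_x\cK(u,B_R(x)).
\]
By Theorem~\ref{hol}, the family $\{u(z+\cdot):u(z)>t_0\}$ has compact closure for locally uniform convergence. Each $w$ in this closure satisfies $w(0)\ge t_0$ and~\eqref{sparse}, so it is not one-dimensional. We cover the closure with finitely many of the neighborhoods given by Lemma~\ref{count}. It follows that, for large $R$,
\begin{equation}\label{VG}
V(R)\le CR^{-2}G(3R).
\end{equation}

\medskip\noindent\emph{Step 3: the volume controls the energy.}
We claim that, for $a<n-\sigma$,
\begin{equation}\label{GV}
V(R)=O(R^a)\quad\Longrightarrow\quad G(R)=O(R^a)\qquad\text{as }R\to+\infty.
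\end{equation}
The proof is an iteration over levels in the spirit of~\cite{KM}. Set
\[
b:=\frac{n-\sigma-a}p>0,\qquad Y(R,\lambda):=\sup_x\Big(R^{-n}\int_{B_R(x)}(u-\lambda)_+^p\Big)^{1/p}.
\]
Let $\psi:=(u-\lambda)_+$ with $\lambda\ge-1$, and let $\eta$ be a cutoff between $B_{R/2}(x_0)$ and $B_R(x_0)$. We test~\eqref{EL} with $\eta^p\psi$. As in the usual Caccioppoli inequality~\cite{DKP}, Young's inequality gives
\[
|\delta u|^{p-2}\delta u\,\delta(\eta^p\psi)\ge c|\delta(\eta\psi)|^p-C\big(\psi(x)^p+\psi(y)^p\big)|\delta\eta|^p.
\]
Moreover, $\int|\delta\eta|^pK\,dy\le CR^{-\sigma}(1+|x-x_0|/R)^{-n-\sigma}$, and $-W'(u)\le C\chi_{\{u>t_0\}}$. Hence, for large $R$ and with $Z:=Y(R,\lambda)+R^{-b}$,
\begin{equation}\label{cacc}
\iint|\delta(\eta\psi)|^pK\le CR^{n-\sigma}Y(R,\lambda)^p+CV(R)\le CR^{n-\sigma}Z^p.
\end{equation}
By~\eqref{sob}, $R^{-n}\int_{B_{R/2}(x_0)}\psi^{p^*}\le CZ^{p^*}$, where $p^*:=pn/(n-\sigma)$. Since $(\psi-\ell)_+^p\le\ell^{p-p^*}\psi^{p^*}$ for $\ell>0$, for a large constant $C_1$ we get
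\[
Y(R/2,\lambda+C_1Z)\le Z/2.
\]
We apply this $k$ times, starting from radius $2^kR$ and level $-1$. If $Y_j$ is the value obtained at radius $2^jR$, then $Y_{j-1}\le\frac12(Y_j+(2^jR)^{-b})$. Therefore $\sum_{j=0}^kY_j\le2Y_k+CR^{-b}$, and the total increase of the level is at most $C(Y_k+R^{-b})$. It follows that $Y(R,-1)\le C(Y_k+R^{-b})$. Here $Y_k=Y(2^kR,-1)\to0$ as $k\to+\infty$ by~\eqref{sparse}, so $Y(R,-1)\le CR^{-b}$.

Now take $\lambda=-1$. In $\cK(u,B_{R/4}(x_0))$, the pairs in $B_{R/2}(x_0)\times B_{R/2}(x_0)$ are controlled by~\eqref{cacc}. The others contribute at most $CR^{n-\sigma}Y(R,-1)^p$. Both bounds are $O(R^a)$, which proves~\eqref{GV}.

\medskip
By~\eqref{Sest}, $G(R)=O(R^{n-\sigma})$. Each use of~\eqref{VG} and~\eqref{GV} lowers the exponent by $2$. After finitely many steps we find that $G(R)\to0$, so $u$ is constant.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{TD}]
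The statement on stable solutions is contained in Proposition~\ref{adm}. Let $u$ be a monotone solution in $\R^{d+1}$. By Proposition~\ref{adm}, $\underline u$ and $\overline u$ are one-dimensional. By Lemma~\ref{monmin}, a blow-down $v$ of $u$ is not constant. Either $\partial_{d+1}v\not\equiv0$, or $v$ is one-dimensional by Lemma~\ref{reduce}. In both cases Proposition~\ref{rigid} shows that $u$ is one-dimensional.
\end{proof}

\appendix

\section{Some technical results on the regularized problem}\label{App}

\begin{proof}[Proof of Lemma~\ref{lin}]
Here constants may depend on $\tau$, $W$ and the cutoffs. Let $u_h:=u(\cdot+he)$, $w:=u_h-u$ and
\[
b(h,x,t):=W'(t)+\int(1-\theta(y))\,g_\tau(t-u_h(y))\,K(x-y)\,dy.
\]
The substitution $y\mapsto y-he$ shows that $b$ is $C^1$ in $(h,t)$ for small $h$, uniformly for $x$ in compact subsets of the interior of $\{\theta=1\}$. At $(0,x,u(x))$ we have $\partial_hb=-f(x)$ and $\partial_tb=a(x)$. Subtracting the equations for $u_h$ and $u$ gives
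\begin{equation}\label{diffq}
\frac12\iint J_h\,\delta w\,\delta\xi+\int\big(b(h,x,u_h)-b(0,x,u)\big)\xi=0,
\end{equation}
where $J_h:=\theta(x)\theta(y)K\int_0^1\Phi_\tau''(\delta u+t\,\delta w)\,dt$ is comparable to $\theta(x)\theta(y)K$. With $\xi=\eta^2w$ and~\eqref{alg}, we obtain
\begin{equation}\label{boot}
\|\eta w\|_{H^{\sigma/2}}\le C\big(|h|+\|w\|_{L^2(\operatorname{supp}\theta)}\big).
\end{equation}
Suppose that $w=O(|h|^\beta)$ in $L^2_{\rm loc}(B)$ for some $\beta\in[0,1]$. By~\eqref{boot}, the second differences of $u$ are $O(|h|^{\beta+\sigma/2})$ in $L^2_{\rm loc}(B)$. By the standard comparison of first and second differences, $w=O(|h|^{\min\{1,\beta+\sigma/4\}})$. Starting from $\beta=0$, we reach $\beta=1$ in finitely many steps.

Thus $w/h\to\phi$ weakly in $H^{\sigma/2}_{\rm loc}(B)$. The quotient $J_h/K$ is bounded and converges in measure to $J/K$. Dividing~\eqref{diffq} by $h$, we get $\cQ(\phi,\xi)=\int f\xi$. Finally, $\cQ(\xi,\xi)$ coincides with the quadratic form in Definition~\ref{regdef}.
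\end{proof}

\begin{proof}[Proof of Lemma~\ref{slide}]
A minimizer $w$ in the given class exists by the direct method. Let $h\in[0,t]$ be the least number with $w\le u^h$, and suppose that $h>0$. Set $U:=u^h$. Since $u$ is uniformly continuous, $\operatorname{ess\,sup}_B(w-U)=0$. Thus
\[
\xi:=(w-U+\epsilon)_+\chi_B
\]
is not identically zero for any $\epsilon>0$. It belongs to $W^{s,p}(\R^n)$ because $\sigma<1$. For small $\epsilon$, the functions $w-\lambda\xi$ with $\lambda\in[0,1]$ are competitors. We differentiate at $\lambda=0$ and subtract the equation for $U$. Since $|w-U|\le\epsilon$ where $\xi>0$, we find that, as $\epsilon\to0$,
\[
\frac12\iint\big(g_0(\delta w)-g_0(\delta U)\big)\,\delta\xi\,K\le o(1)\int\xi.
\]
On $B\times B$ the integrand is nonnegative. If $\xi(x)>0$ and $y\notin B$, then $\delta w-\delta U\ge U(y)-u(y)-\epsilon$. So $g_0(\delta w)-g_0(\delta U)$ is at least a fixed $c>0$ when $y$ lies in the concentric ball of twice the radius, and at least $-C\epsilon^\kappa$ otherwise. The left-hand side is therefore at least $(c-C\epsilon^\kappa)\int\xi$, a contradiction.

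Hence $w\le u$. In the same way, $w\ge u$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{approx}]
Let $\tau_k\to0^+$. Choose $W_k\in C^2(\R)$ converging uniformly to $W$ on $[-1,1]$, and constant on each of $(-\infty,-1]$ and $[1,+\infty)$. If $W\in C^1$, we take the $W_k$ uniformly Lipschitz.

Let $B:=B_R$, and let $u$ be either a minimizer in $B_{R'}$ or a monotone solution. We consider the class of functions equal to $u$ outside $B$ that take values in $[-1,1]$ in the first case, and lie between $u^{-t}$ and $u^t$, for a fixed $t>0$, in the second. Let $u_k$ minimize $\cK_{\tau_k}(\cdot,B)+\int_BW_k$ in this class.

Replacing $u$ in $B$ by a fine mollification gives a competitor $\tilde u$ that is Lipschitz in $B$ and whose energy $\cE$ is arbitrarily close to that of $u$. Since $\Phi_\tau\le C|\cdot|$ and $\sigma<1$, the regularized energies of $\tilde u$ converge to $\cE(\tilde u,B)$. By~\eqref{Phi}, the $u_k$ are bounded in $W^{\sigma/q,q}(B)$. A subsequence therefore converges in $L^1(B)$ to a competitor $w$, and Fatou's lemma gives
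\begin{equation}\label{wu}
\cE(w,B)\le\cE(u,B).
\end{equation}

\medskip\noindent\emph{Proof of (i).}
Truncation at $\pm1$ does not increase the regularized energy. So $u_k$ is an unconstrained minimizer, and hence a regular state in $B$. It remains to show that $w=u$.

By~\eqref{wu} and~\eqref{subm}, both $w_1:=\min\{u,w\}$ and $w_2:=\max\{u,w\}$ are minimizers in $B_{R'}$. Suppose that they differ. For $x$ in the annulus $A:=B_{R'}\setminus\overline B$, let
\[
F(x,\lambda):=\int_B\big(|\lambda-w_1(y)|^p-|\lambda-w_2(y)|^p\big)K(x-y)\,dy.
\]
Then $F\in C^1$ and $\partial_\lambda F>0$. Let $\Psi_h$ be the flow of $X\in C_c^\infty(A,\R^n)$. The energies of $w_1\circ\Psi_h^{-1}$ and $w_2\circ\Psi_h^{-1}$ both have zero derivative at $h=0$. Their difference is a constant plus $\int_AF(x,u\circ\Psi_h^{-1})\,dx$. Thus
\[
\int_A\big(\nabla_xF(x,u)\cdot X+F(x,u)\operatorname{div}X\big)\,dx=0.
\]
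This says that $x\mapsto F(x,u(x))$ is locally Lipschitz in $A$, with gradient $\nabla_xF(x,u)$. Since $\partial_\lambda F>0$, the function $u$ is locally Lipschitz as well, and the chain rule gives $\nabla u=0$. So $u$ is constant in the connected set $A$, against our assumption.

\medskip\noindent\emph{Proof of (ii).}
An entire minimizer that is constant outside a ball is constant by Lemma~\ref{liou}, and constants belong to $\cS$. For any other entire minimizer, part~(i) applies for every $R$ with a suitable $R'$. If $p=2$, then $\Phi_\tau=\Phi_0$, so stable solutions are regular states in every ball with any parameter.

Let $u$ be a monotone solution. By~\eqref{wu} and Lemma~\ref{slide}, $w=u$. We claim that $u_k\to u$ in $L^\infty_{\rm loc}(B)$. Given $x_0\in B$ and $\epsilon>0$, choose $r$ such that $B_{2r}(x_0)\subset B$ and $|u-u(x_0)|\le\epsilon$ there. Set
\[
r_j:=(1+2^{-j})r,\qquad\lambda_j:=u(x_0)+(3-2^{-j})\epsilon,\qquad A_j:=|\{u_k>\lambda_j\}\cap B_{r_j}(x_0)|.
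\]
Truncating $u_k$ from above at level $\lambda_j$ in $B_\rho(x_0)$, with $\rho\in(r_{j+1},r_j)$, produces a competitor. We use Lemma~\ref{trunc} and the Lipschitz bound on $W_k$, and we average in $\rho$. This gives
\[
A_{j+1}^{1-\sigma/n}\le C2^{(q+1)j}A_j,
\]
with $C$ independent of $j$ and $k$. Since $A_0\to0$ as $k\to+\infty$, for large $k$ we have $A_j\to0$. That is, $u_k\le u(x_0)+3\epsilon$ in $B_r(x_0)$. The bound from below is symmetric, and the claim follows by a covering argument.

For large $k$, the function $u_k$ therefore stays at positive distance from both obstacles in $B_{R/2}$. Its first variation vanishes there and its second variation is nonnegative, so it is a regular state in $B_{R/2}$. Since $R$ is arbitrary, $u\in\cS$.
\end{proof}

\end{document}
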